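# The critical vacant set of continuum percolation with unbounded radii in $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacant set of Poisson Boolean percolation at its critical intensity. Ahlberg, Tassion and Teixeira described this regime in the plane. We treat every dimension $d\ge3$, and allow unbounded radii with power-law tails. If the radius has a finite moment of an order depending only on $d$, then at criticality:

- The annulus with radii $r$ and $r^\gamma$ has no vacant crossing with probability at least $(\log\log r)^{-o(1)}$, where $\gamma=\gamma(d)$.
- The vacant set almost surely has no unbounded component.
- The one-arm probability decays at an explicit rate.

The proof uses neither planarity nor a gluing inequality. It combines an entropy inequality for distinct clusters with a superposition of interfaces.

## 1 Introduction

One of the oldest questions in percolation is whether an infinite cluster exists at the critical point. In the plane it is answered by duality and Russo–Seymour–Welsh theory. For Bernoulli percolation in dimensions $3\le d\le10$ it was settled only in 2026. Kozma and Nitzan [14] had reduced it to a gluing inequality, which was proved in [16, 17]. Wu and Yang [20] then gave a different proof, and Feng [12] obtained polynomial decay of the one-arm probability.

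Each of these proofs rests on an exact inequality for independent edges or hyperedges. The vacant set of the Boolean model lacks that structure. Deleting one ball may open several unrelated passages, and a large ball may border arbitrarily many clusters.

**The critical vacant set.** Take a Poisson process of intensity $\lambda$ in $\mathbb R^d$, and place at each point a closed ball with an independent radius of law $\mu$ on $(0,\infty)$. The *vacant set* $\mathcal V$ is the complement of the union of the balls, and its components are called *clusters*. We write $A\leftrightarrow A'$ if a vacant path joins $A$ to $A'$, and $B_r$ for the ball of radius $r$ around the origin. The critical intensity is
$$\lambda^\star=\inf\{\lambda:\mathbb P_\lambda[0\leftrightarrow\infty]=0\}.$$
It lies in $(0,\infty)$ whenever $\mu$ has a finite $d$-th moment [2, 18].

For $d=2$, Theorem 1.1 of [1], together with [2], shows that crossing probabilities are non-degenerate at $\lambda^\star$ and that no cluster is unbounded there. We prove a counterpart in higher dimensions under the condition
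$$\int_0^\infty x^m\,\mu(dx)<\infty. \tag{1.1}$$

**Theorem 1.1.** *For every $d\ge3$ there are $m=m(d)$ and $\gamma=\gamma(d)$ with the following property. If (1.1) holds, then there is $c>0$ such that, for every $\delta>0$ and all large $r$,*

1. $\mathbb P_{\lambda^\star}[B_r\leftrightarrow\partial B_{2r}]\ge c$;
2. $\mathbb P_{\lambda^\star}[B_r\leftrightarrow\partial B_{r^\gamma}]\le1-(\log\log r)^{-\delta}$.

The first bound is standard. The second is the main point, and it has the following consequence.

**Theorem 1.2.** *Under the same assumptions, the vacant set at $\lambda^\star$ almost surely has no unbounded component. Moreover, for every $\delta>0$ and all large $r$,*
$$\mathbb P_{\lambda^\star}[0\leftrightarrow\partial B_r]\le\exp\big(-(\log\log r)^{1-\delta}\big).$$

*Remark.* No regularity of $\mu$ is assumed. Exponential and log-normal radii are covered, as are power laws of sufficiently large exponent. The optimal hypothesis would be $m=d$, and we do not reach it; see Section 7.

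The proof has three steps.

**Finite-size criterion.** We show first that an annulus with radii $r$ and $r^a$ is blocked with at least polynomial probability at $\lambda^\star$. Otherwise every small ball in a large region would meet a long cluster. Isoperimetry would then produce more contacts between clusters than the argument of Aizenman, Kesten and Newman [5] allows, unless one cluster were dominant.

**Decoupling of distinct clusters.** Suppose that each of $N$ sets is unlikely to be enclosed in clusters of its own. We prove that enclosing all of them has probability exponentially small in $N$. When each variable borders boundedly many clusters, this is an adaptive form of Shearer's inequality [8]. To reduce to that case, we use the first step to imitate large balls by smaller ones.

**Superposition of interfaces.** If a cluster with a macroscopic boundary is not too rare, the FKG inequality lets us superpose many displaced copies of that boundary. About $h$ copies cut a region into at least $h^2$ pieces, which conflicts with the second step. The delicate point is to make the resulting bound summable over scales.

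**Some previous works.** Sharpness away from the critical point in higher dimensions is studied in [11, 9]. We know of no published result excluding critical vacant percolation for $d\ge3$.

Section 3 adapts the two-arm estimates of [5, 7] and [20, Lemma 2.2]. The inequality $1/2>1/d$ is used there as it is in [20]. Relative entropy along an exploration appears in [10]. Section 4 uses a two-stage construction in the spirit of [3, 1], a comparison of influences in the spirit of [4], and a form of reverse hypercontractivity [6]. The renormalizations follow [13] and [1, Section 3].

**Organization of the paper.** Section 2 collects preliminaries. The three steps occupy Sections 3, 4 and 5. The theorems are deduced in Section 6, and Section 7 lists open problems.

## 2 Notation and preliminary results

We assume (1.1) throughout. After a dilation we may suppose that $\mu((\sqrt d,\infty))>0$. The closed and open balls are $B(x,r)$ and $B^\circ(x,r)$. We usually omit $\lambda$ from the notation, and write $\mathbb P^R$ for the law obtained by discarding the balls of radius larger than $R$.

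Constants $c,C$ may depend on $d$, $\mu$ and $\delta$, but are uniform in $\lambda\in[\lambda^\star/2,2\lambda^\star]$. The exponents $a_0,a,\kappa,b$ introduced below depend only on $d$, as does the implied constant in $k^{O(1)}$. The exponent $m$ is chosen last, large in terms of all of these.

### 2.1 Standard inequalities

An event is *increasing* if it is preserved by adding balls. We use the FKG inequality for Poisson processes [15] and for product measures. An event determined by the balls meeting a bounded set has a probability that is continuous in $\lambda$. By (1.1), for $L,R\ge1$,
$$\mathbb P[\text{a ball of radius}>R\text{ meets }B_L]\le C(L+R)^dR^{-m}. \tag{2.1}$$
We also use the following classical bound:
$$N\text{ spheres cut }\mathbb R^d\text{ into at most }C(N+1)^d\text{ components.} \tag{2.2}$$

Finally, let $0\le f\le1$ on some probability space, and let $Q$ have density $f/\mathbb Ef$. If $H_1,H_2,\dots$ are independent events, then Pinsker's inequality and superadditivity of relative entropy give
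$$\sum_i\big(Q[H_i]-\mathbb P[H_i]\big)^2\le\log(1/\mathbb Ef). \tag{2.3}$$

### 2.2 Lower bounds on connections

**Lemma 2.1.** *Let $X\subset\mathbb R^d$ be a random set with $\mathbb Z^d$-invariant law. Suppose that, for large $r$, events determined by $X$ in two balls of radius $2r$ at distance at least $r$ have covariance at most $Cr^{d-m}$. Let $h(r)$ be the probability that a path in $X$ joins $B_r$ to $\partial B_{2r}$. There are $c,r_*>0$ such that if $h(r)\le c$ for some $r\ge r_*$, then $h(10^jr)=O(10^{j(d-m)})$.*

*Proof.* Cover $\partial B_{12r}$ and $\partial B_{18r}$ by boundedly many balls of radius $r$, centered at nearby lattice points. A crossing at scale $10r$ visits one ball of each family. Hence $h(10r)\le Ch(r)^2+Cr^{d-m}$, and the claim follows by iteration. ∎

Apply this to $X=\mathcal V$. If $h(r)<c$ at $\lambda^\star$, the same holds at some $\lambda<\lambda^\star$, where there would then be no unbounded cluster. This proves part 1 of Theorem 1.1.

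A union bound over unit balls and FKG now give $c_0>0$ such that $\mathbb P_{\lambda^\star}[0\leftrightarrow\partial B_u]\ge2c_0u^{-d}$ for all $u\ge1$. We say that $\mathsf H(r)$ holds at $\lambda$ if
$$\mathbb P_\lambda[0\leftrightarrow\partial B_u]\ge c_0u^{-d}\qquad\text{for all }1\le u\le r.$$

**Lemma 2.2.** *Assume $\mathsf H(r)$, and let $y,z\in B_r$. With probability at least $cr^{-4d}$, the balls $B(y,1)$ and $B(z,1)$ are vacant and are connected inside $B_{3r}$.*

*Proof.* Choose $o$ at distance $r$ from both $y$ and $z$. By rotation invariance and a union bound, $o$ is connected to $B(y,1)$ inside $B(o,r)$ with probability at least $cr^{1-2d}$. The same holds for $z$, and FKG concludes. ∎

### 2.3 Local continuity

Our basic quantity is
$$\varepsilon(k,n)=\mathbb P[\text{every cluster meeting }B_k\text{ has diameter at most }n].$$

**Lemma 2.3.** *The nondecreasing function $\varepsilon(k,\cdot)$ has a jump of size at most $C/n$ at each $n\ge\max(k,100)$.*

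*Proof.* Let $R=n/100$. By (2.1), it suffices to show that $\mathbb P^R$-almost surely no cluster has diameter exactly $n$.

The diameter of such a cluster is attained at two boundary points. They lie on balls of the process, with centers $x_1,x_2$ say. The families $\mathcal B_i$ of balls meeting $B(x_i,2R)$ are finite and disjoint. Moreover,
$$n=\sup\{|y_1-y_2|:y_1\in K_1,\ y_2\in K_2\}$$
for some components $K_i$ of $B^\circ(x_i,2R)\setminus\bigcup\mathcal B_i$.

If $\mathcal B_1$ is translated by $z$, this supremum is a convex function of $z$ which is nowhere locally constant. Its level sets are therefore Lebesgue null. The multivariate Mecke formula [15] shows that the event has probability zero. ∎

## 3 Finite-size criterion for percolation

### 3.1 Counting contacts

Let $k$ be large and $n\ge100k$. Let $\mathcal C$ be the family of components of $\mathcal V\cap B_n^\circ$ whose closure meets $\partial B_n$. For $\Gamma\in\mathcal C$ put
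$$\Gamma^+=\{x\in\mathbb Z^d:\overline\Gamma\cap B(x,8k)\ne\emptyset\}.$$
Let $\mathcal A_x$ be the event that $B(x,2k)$ meets two members of $\mathcal C$.

**Lemma 3.1.** *Assume $\mathsf H(2k)$. For every $w:\mathbb Z^d\to[0,1]$ supported in $B_{n/2}$,*
$$\sum_xw(x)\,\mathbb P^k[\mathcal A_x]\le k^{O(1)}\log n\;\mathbb E^k\sum_{\Gamma\in\mathcal C}\|w\mathbf 1_{\Gamma^+}\|_2+1.$$

*Proof.* Cover $B_{2k}$ by $Ck^d$ open unit balls centered in $B_{2k}$. Split $\mathbb Z^d$ into $Ck^d$ classes whose points are more than $20k$ apart. At the price of a factor $k^{O(1)}$, we may restrict the sum to one class and fix two of the unit balls, $U$ and $U'$. We then replace $\mathcal A_x$ by the event $\mathcal A'_x$ that $x+(U\cup U')$ meets two members of $\mathcal C$.

Let $G_x$ be the event that $x+U$ and $x+U'$ are vacant and connected inside $B(x,6k)$. It depends only on the set $\omega_x$ of balls meeting $B(x,6k)$, and these balls lie in $B(x,8k)$.

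Let $F=|\mathcal C|$. Let $F_x$ be its value after adding $x+U$ and $x+U'$ to $\mathcal V$ and declaring them connected. Then $F_x$ is increasing in $\omega_x$, equals $F$ on $G_x$, and is at most $F-\mathbf 1_{\mathcal A_x'}$. With $\chi_x=\mathbb P^k[G_x]-\mathbf 1_{G_x}$, FKG gives
$$\mathbb P^k[G_x]\,\mathbb P^k[\mathcal A'_x]\le\mathbb E^k[F\chi_x].$$
The number of $\Gamma$ with $x\notin\Gamma^+$ is independent of $\omega_x$. Using Lemma 2.2, we obtain
$$ck^{-4d}\sum_xw(x)\mathbb P^k[\mathcal A'_x]\le\mathbb E^k\sum_\Gamma Z(\Gamma),\qquad Z(\Gamma)=\sum_{x\in\Gamma^+}w(x)\chi_x,$$
where $x$ runs over the points of the chosen class in $B_{n/2}$.

Condition on the balls belonging to no $\omega_x$. Each $\Gamma$ contains a component of $(\mathcal V\cap B^\circ_n)\setminus\bigcup_xB(x,8k)$. By (2.2), the number of such components has polynomially bounded expectation. Explore from one of them, revealing $\omega_x$ when the closure of the explored set meets $B(x,8k)$. This exhibits $Z(\Gamma)$ as the final value of a martingale whose increments are bounded by the predictable numbers $w(x)$.

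Apply Azuma's inequality for each dyadic value of $\|w\mathbf 1_{\Gamma^+}\|_2$ above $e^{-2\log^2n}$. Outside an event of probability $e^{-c\log^2n}$, we get
$$Z(\Gamma)\le\log n\,\|w\mathbf 1_{\Gamma^+}\|_2+e^{-\log^2n}.$$
Summing over $\Gamma$, and bounding the errors by a sum over starting components, completes the proof. ∎

Let $\mathrm{Two}(x;k,n)$ be the event that two components of $\mathcal V\cap B^\circ(x,n)$ meet $B(x,k)$ and reach $\partial B(x,n)$. This event shrinks as $n$ grows.

**Corollary 3.2.** *There is $a_0=a_0(d)$ such that $\mathbb P[\mathrm{Two}(0;k,k^{a_0})]\le1/k$ whenever $k$ is large and $\mathsf H(2k)$ holds.*

*Proof.* Take $w=\mathbf 1_{B_{n/2}}$. If $\Gamma^+$ meets $B_{n/2}$, then $|\Gamma^+|\ge cn$, so $\|w\mathbf 1_{\Gamma^+}\|_2\le C|\Gamma^+|/\sqrt n$. By (2.2), $\mathbb E^k\sum_\Gamma|\Gamma^+|\le k^{O(1)}n^d$. For $x\in B_{n/2}$, the event $\mathrm{Two}(x;k,2n)$ implies $\mathcal A_x$. Its $\mathbb P^k$-probability is thus at most $k^{O(1)}n^{-1/2}\log n$. Take $2n=k^{a_0}$ with $a_0$ large, and use (2.1). ∎

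### 3.2 Blocking an annulus

**Proposition 3.3.** *There is $a=a(d)>a_0+1$ such that, for all $\lambda\ge\lambda^\star$ and all large $k$,*
$$\mathbb P^{k/10}_\lambda[B_k\not\leftrightarrow\partial B_{k^a}]\ge k^{-5da}.$$

*Proof.* By monotonicity we may take $\lambda=\lambda^\star$. Suppose the bound fails for some large $k$. Put $n=k^a/2$ and $t=n/\log^2n$, and define
$$w(x)=e^{-|x|_1/t},\qquad X=\sum_{x\in B_{n/2}}w(x)\mathbf 1_{\mathcal A_x},\qquad\hat\Gamma=\{x\in\mathbb Z^d:\Gamma\cap B(x,k)\neq\emptyset\}.$$
The $w$-mass outside $B_{n/2}$ is smaller than any power of $1/n$.

We first work under $\mathbb P^k$. By (2.1), we have $\mathbb P^k[B_k\not\leftrightarrow\partial B_{2n}]\le n^{-4d}$. Together with (2.2), this shows that the following event $\mathcal E$ has probability at least $1-Cn^{-3d}$: every lattice point of $B_{2n/3}$ lies in some $\hat\Gamma$, and no point lies in more than $k^{O(1)}$ of the sets $\Gamma^+$.

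Let $\mathrm{Per}(\hat\Gamma)$ be the $w$-mass of the inner vertex boundary of $\hat\Gamma$. On $\mathcal E$, the event $\mathcal A_x$ occurs at each such boundary point $x\in B_{n/2}$. Hence
$$\sum_\Gamma\mathrm{Per}(\hat\Gamma)\le k^{O(1)}X+1. \tag{3.1}$$

Call $\Gamma$ *dominant* if $w(\hat\Gamma)\ge0.95\,w(\mathbb Z^d)$. If it is not dominant, then
$$w(\hat\Gamma)\le Ct\,\mathrm{Per}(\hat\Gamma). \tag{3.2}$$
To see this, take two independent points with law proportional to $w$, and pass from one to the other one coordinate at a time. In one coordinate, the probability of crossing a given edge is at most $Ct$ times the probability of either of its endpoints.

Let $q=d/(d-1)$. The Sobolev inequality $\|g\|_q\le C\|\nabla g\|_1$ on $\mathbb Z^d$, applied to $g=w\mathbf 1_{\hat\Gamma}$, now gives $\|g\|_q\le C\,\mathrm{Per}(\hat\Gamma)$. If $\Gamma^+$ meets $B_{n/2}$, then $\Gamma$ has diameter at least $2t$, so $\|g\|_q\ge ct^{1/q}\|g\|_\infty$. Since $q\le3/2$, interpolation yields $\|g\|_2\le Ct^{-1/6}\|g\|_q$. For every such non-dominant $\Gamma$, therefore,
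$$\|w\mathbf 1_{\Gamma^+}\|_2\le Ck^d\|g\|_2\le Ck^dt^{-1/6}\,\mathrm{Per}(\hat\Gamma).$$

On $\mathcal E$ there are at most $k^{O(1)}$ dominant components, and each has $\|w\mathbf 1_{\Gamma^+}\|_2\le Ct^{d/2}$. The event $\mathcal E^c$ contributes at most $k^{O(1)}$ to the expectation in Lemma 3.1, by Cauchy–Schwarz and (2.2). That lemma and (3.1) give
$$\mathbb E^kX\le k^{O(1)}\log n\,\big(t^{-1/6}\,\mathbb E^kX+t^{d/2}\big).$$
For large $a$ it follows that $\mathbb E^kX\le k^{O(1)}t^{d/2}\log n$.

If $\mathcal E$ occurs and no component is dominant, then (3.1) and (3.2) force $X\ge k^{-O(1)}t^{d-1}$. As $d\ge3$, we can choose $a$ so that a dominant component exists with probability at least $1-1/k$.

Call $0$ *good* if, for some $\Gamma\in\mathcal C$, the points $x\in\hat\Gamma\cap B_{n/2}$ at which $\mathrm{Two}(x;k,k^{a_0})$ fails have mass at least $0.9\,w(\mathbb Z^d)$. Define good sites of the planar lattice $\lfloor t/10\rfloor\mathbb Z^2\times\{0\}^{d-2}$ by translation. By Corollary 3.2, Markov's inequality and (2.1), a site is good with $\mathbb P_{\lambda^\star}$-probability greater than $1-C/k$. The same holds at some $\lambda>\lambda^\star$.

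The sets of points attached to two neighboring good sites intersect, so the corresponding components belong to one cluster. It remains to show that the good sites percolate at $\lambda$, which contradicts the definition of $\lambda^\star$.

For $L$ a multiple of the mesh, let $p(L)$ be the probability that a $3L\times L$ rectangle has no lengthwise crossing by good sites. Seven such crossings produce a crossing of a $9L\times L$ rectangle, and a $9L\times3L$ rectangle contains two of these at distance $L$. By (2.1),
$$p(3L)\le49\,p(L)^2+C/L\qquad\text{for }L\ge10n.$$
For $L_0\in[10n,11n]$ we have $p(L_0)\le C\log^4n/k$. Hence $\sum_jp(3^jL_0)<\infty$. Borel–Cantelli, applied to alternately horizontal and vertical rectangles with a common corner, gives an infinite path of good sites. ∎

## 4 Decoupling of distinct clusters

Set $\kappa=4a$ and $b=5d\kappa^3$. In Sections 4 and 5 we assume that
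$$\lambda\in[\lambda^\star,2\lambda^\star],\qquad k\text{ is large},\qquad\mathsf H(2k)\text{ holds},\qquad k^\kappa\le n\le k^{\kappa^3}. \tag{4.1}$$

A point $x$ is *bad* if all clusters meeting $B(x,k)$ have diameter at most $n$. Two points $x,y$ are *linked* if one cluster meets both $B(x,k)$ and $B(y,k)$. A finite set is *spaced* if its points are at least $4k^a$ apart. For $A\subset S$, let
$$I_S(A)=\{\text{all points of }A\text{ are bad, and none is linked to a point of }S\setminus A\}.$$

**Proposition 4.1.** *Let $S\subset B_{n^2}$ be spaced and partitioned into $A_1,\dots,A_N$. If $\mathbb P[I_S(A_i)]\le v\le1/100$ for all $i$, then*
$$\mathbb P\Big[\bigcap_iI_S(A_i)\Big]\le Cv^{cN}+k^{-c}.$$

### 4.1 Separation events

Fix a family of triples of points, each triple having diameter greater than $2(10R)^a$. Let $E$ be the property of an open set that none of its components contains one of these triples. If $E$ depends only on the part of the set inside some ball $B_L$, we call it an *$R$-separation event*.

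We write $E^\bullet(x,r)$ and $E^\circ(x,r)$ for the events that $\mathcal V\setminus B(x,r)$ and $\mathcal V\cup B^\circ(x,r)$, respectively, satisfy $E$. Because the triples have large diameter,
$$E^\bullet(x,r)\cap\{B(x,r)\not\leftrightarrow\partial B(x,\rho)\}\subset E\qquad\text{for }r<\rho\le(10R)^a. \tag{4.2}$$

### 4.2 A two-stage construction

Let $R_0$ and $M$ be large constants. A ball is *large* if its radius exceeds $R_0$. Write $\mu|_{(0,R_0]}$ as a sum of $M$ measures of equal mass, at least $cM$ of which are carried by $[\sqrt d,R_0]$. The small balls centered in the cube $x+[-\frac12,\frac12]^d$, for $x\in\mathbb Z^d$, then split into $M$ independent *blocks*. Each block is non-empty with the same probability $p\asymp1/M$.

For each block $e$, let $\xi_e$ be a sample of the block conditioned to be non-empty, and let $\sigma_e$ be an independent Bernoulli$(p)$ *bit*. The balls of $\xi_e$ are present exactly when $\sigma_e=1$. This reproduces the Poisson process.

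The *environment* $\xi$ consists of the large balls and all the $\xi_e$. A bit is *covering* if its radii are at least $\sqrt d$. Turning it on covers its cube, whatever the environment.

**Lemma 4.2.** *If $R_0$, and then $M$, are chosen large enough, then for every $R\ge R_0$ and every $R$-separation event $E$,*
$$\mathbb E^R\big[\mathbb P^R[E\mid\xi]^{-b}\big]\le\mathbb P^R[E]^{-2b}.$$

*Proof.* Group the large balls into blocks as well, according to the cube of the center and the class $(u,2u]$ of the radius, where $u=2^iR_0<R$. We reveal $\xi$ in rounds: one for each class, from largest to smallest, and a last one for the $\xi_e$. Within a round, each block is revealed at an independent uniform time $s\in[0,1]$. Only finitely many blocks matter. Let $Y$ be the current conditional probability of $E$.

In each round we attach to $x\in\mathbb Z^d$ a radius $r$ and an increasing event $H_x$ of unrevealed variables.

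- In the round of class $(u,2u]$, we take $r=10u$. The event $H_x$ says that the balls of radius at most $u$ separate $B(x,r)$ from $\partial B(x,r^a)$. Its probability is at least $\beta=r^{-5da}$, by Proposition 3.3. Put $\rho=3r^a$.
- In the last round, we take $r=2R_0$. The event $H_x$ says that every cube meeting $B(x,r)$ has a covering bit turned on. Its probability is at least some $\beta=\beta(R_0)$ independent of $M$, even if one bit is forced off. Put $\rho=10R_0$.

These events are independent at distances beyond $\rho$, and $E^\bullet(x,r)\cap H_x\subset E$. Let $Y_x^\bullet$ be the current probability of $E^\bullet(x,r)$, and put $g_x=Y_x^\bullet/Y-1$. By FKG, conditioning on $E$ raises the probability of $H_x$ by at least $\beta g_x$. So (2.3) gives
$$\sum_xg_x^2\le C\rho^d\beta^{-2}\log(1/Y). \tag{4.3}$$

For $q\in[b,2b]$ we have
$$\partial_s\mathbb E[Y^{-q}]=\sum_e\mathbb E\big[(Y^{+})^{-q}-(Y^{-})^{-q}\big],$$
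where $Y^+$ and $Y^-$ are computed with the block $e$ revealed and unrevealed, respectively.

Fix a block $e$ at $x$, and let $p_e$ be its probability of being non-empty. Let $Y^0$ be the value of $Y$ when $e$ is empty, and put $\hat g=Y_x^\bullet/Y^0-1$. By FKG, $\hat g\le1/\beta$. We may therefore assume $p_e(1+\hat g)\le1/(2b)$.

Given the other blocks, $Y^+$ is at least $Y^0$, has mean $Y^-$, and has variance at most $\alpha_e(Y^0\hat g)^2$. Here $\alpha_e=p_e\le Cu^{-m}$ for large blocks, and $\alpha_e=p^2$ in the last round. By Taylor's formula, the term indexed by $e$ is at most $q^2\alpha_e\mathbb E[(Y^0)^{-q}\hat g^2]$.

Given the other blocks, $Y\le Y^0(1+p_e\hat g)$ with probability at least $1/2$. When this happens, $(Y^0)^{-q}\le3Y^{-q}$ and $\hat g\le4g_x$. Using (4.3), we find
$$\partial_s\mathbb E[Y^{-q}]\le\eta q^2\,\mathbb E\big[Y^{-q}\log(1/Y)\big],\qquad\eta=C\rho^d\beta^{-2}\sum_{e\text{ at }0}\alpha_e.$$

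Thus $\mathbb E[Y^{-q}]$ does not increase if $1/q$ grows at rate $\eta$. For large $m$, the sum of $\eta$ over the large classes is at most $C/R_0$. In the last round, $\eta\le C(R_0)/M$. We make the total at most $1/(2b)$ and start from $q=2b$, so that we end with $q\ge b$. ∎

From now on $R_0$ and $M$ are fixed.

### 4.3 Controlling the crowded cubes

The cube at $x$ is *crowded* if more than $K$ balls of $\xi$ meet $B(x,2R_0)$. A bit in such a cube may border many clusters, so we reveal these bits too. Let $\mathcal G$ be generated by $\xi$ and the bits of the crowded cubes.

**Lemma 4.3.** *Let $R=\sqrt k$ and $L=2n^2$. For a suitable constant $K$, every $R$-separation event $E$ depending only on $B_L$ satisfies*
$$\mathbb E^R\big[-\log\big(\mathbb P^R[E\mid\mathcal G]+1/L\big)\big]\le C\big(1-\log\mathbb P^R[E]\big).$$

*Proof.* We work under $\mathbb P^R$ and put $f=\max(\mathbf 1_E,1/L)$. Reveal $\xi$, and then reveal each crowded bit at an independent uniform time. At time $s\in[0,1]$, let $Y$ be the conditional expectation of $f$, and let $T(s)=\mathbb E[-\log Y]$. Lemma 4.2 and Jensen's inequality give $T(0)\le-2\log\mathbb P^R[E]$. By Gronwall's lemma it suffices to prove that $T'\le C(T+1)$.

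Fix $s$. We use the metric $\mathsf d(y,y')=\min(|\log(y/y')|,1)$. For $y\le y'$, it lies between $1-y/y'$ and $2(1-y/y')$.

For a bit $e$, let $Y_e^0,Y_e^1$ be the values of $Y$ when that bit is forced off and on. Put $\mathsf d_e=\mathsf d(Y_e^0,Y_e^1)$. Define $Y^\bullet(x,r)$ and $Y^\circ(x,r)$ by using $E^\bullet(x,r)$ and $E^\circ(x,r)$ in place of $E$. Set
$$W(x,r)=\mathsf d\big(Y^\circ(x,r),Y^\bullet(x,r)\big),\qquad G(x,r)=\mathsf d\big(Y,Y^\bullet(x,r)\big).$$
Then $G\le W$, and $W$ increases with $r$. For a large constant $r_1$, let
$$\mathsf w(r)=\sum_x\mathbb E\,W(x,r)^2,\qquad\mathsf g(r)=\sum_x\mathbb E\,G(x,r)^2,$$
$$\mathcal I=\sum_e\mathbb E\,\mathsf d_e^2,\qquad\mathcal S=\sup_{r\ge r_1}r^{-b}\mathsf w(r).$$
Since $\mathsf w(r)\le C(L+r)^d$, we have $\mathcal S<\infty$, and $r^{-b}\mathsf w(r)\le1$ for $r\ge R/100$. The constants in Steps 1–3 depend on neither $K$ nor $r_1$.

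*Step 1: rare environments.* Let $r\ge r_1$. Let $H_x$ be the translates of an event determined by the balls of $\xi$ meeting $B_r$. We claim that
$$\sum_x\mathbb E\big[\mathbf 1_{H_x}W(x,r)^2\big]\le C\,\mathcal S\,r^b\big(\mathbb P[H_0]+r^{d-m}\big). \tag{4.4}$$

The variable $W(x,10u)$ does not depend on the balls of $\xi$ contained in $B(x,6u)$. Indeed, these affect the vacant set only inside that ball, and they affect the status only of bits whose balls lie in $B^\circ(x,10u)$.

Suppose first that no ball of radius larger than $r$ meets $B(x,r)$. Then $H_x$ agrees with the event computed without such balls. That event has probability at most $\mathbb P[H_0]+Cr^{d-m}$ and is independent of $W(x,10r)$.

Otherwise a ball with radius in $(u,2u]$ meets $B(x,r)$, for some $u=2^ir$. This has probability at most $Cu^{d-m}$ and is independent of $W(x,10u)$. Summing over $u$ proves (4.4).

*Step 2: opening a ball.* For $r_1\le r\le R/100$, we claim that
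$$\mathsf w(r)\le Cr^{11d}\sqrt{\mathsf w(100r)\,\mathsf g(100r)}+C\mathcal S. \tag{4.5}$$

By (4.4), we may restrict to the event that no ball of radius larger than $r$ meets $B(x,3r)$. Call *inner* the small blocks that can meet $B(x,3r)$, and the large balls of radius at most $r$ that meet it. Condition first on all variables that are not inner.

Suppose $E^\circ(x,r)$ fails. Then either $E$ fails, or each point of some triple lies in $B(x,r)$ or is connected to it. In the second case, fix the three unit balls, from a cover of $B(x,r)$, at which this happens. There are $Cr^{3d}$ choices. If these unit balls are vacant and mutually connected, then $E$ fails. By FKG and Lemma 2.2, the conditional probability that $E^\circ(x,r)$ fails is thus at most $Cr^{11d}$ times the conditional probability that $E$ fails.

Let $\mathcal H$ be the information revealed at time $s$, except for the inner environment and the bits of cubes in $B(x,50r)$. Both $Y'=Y^\bullet(x,100r)$ and $W(x,100r)$ are $\mathcal H$-measurable. Integrate the previous bound over the event $E^\bullet(x,100r)$, which does not involve the inner variables. This gives
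$$\mathbb E\big[1-Y^\circ(x,r)/Y'\mid\mathcal H\big]\le Cr^{11d}\,\mathbb E\big[1-Y/Y'\mid\mathcal H\big].$$
Since $W(x,r)^2\le2W(x,100r)\big(1-Y^\circ(x,r)/Y'\big)$, Cauchy–Schwarz gives (4.5).

*Step 3: closing a ball.* For $r_1\le r\le R$, we claim that
$$\mathsf g(r)\le Cr^{47da}\,\mathcal I+C\mathcal S. \tag{4.6}$$

Let $H$ be the event that the balls of radius at most $r/10$ separate $B(x,r)$ from $\partial B(x,4r^a)$. It is an $(r/10)$-separation event of probability at least $\beta=r^{-5da}$. By Lemma 4.2 and Markov's inequality, the event $\mathbb P[H\mid\xi]<\beta^3$ has probability at most $\beta^b$. By (4.4) at scale $4r^a$, these environments contribute at most $C\mathcal S$.

Fix any other environment. Let $\mathcal J$ be the set of at most $Cr^{da}$ bits on which $H$ depends. Fix also the set of revealed bits, and the values of those outside $\mathcal J$. Let $\sigma$ denote the revealed bits in $\mathcal J$, and let $h(\sigma)$ be the conditional probability of $H$.

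By (4.2) and FKG, followed by expanding the covariance in martingale increments,
$$h\cdot\big(Y^\bullet(x,r)-Y\big)\le\mathrm{Cov}(f,\mathbf 1_H)\le\sum_{e\in\mathcal J\text{ unrevealed}}p\,(Y_e^1-Y_e^0)\le Y\sum_{e\in\mathcal J}\mathsf d_e.$$
The covariance is taken over the unrevealed bits. Thus $G(x,r)\le h^{-1}\sum_{e\in\mathcal J}\mathsf d_e$.

The increasing event $\{h\ge\beta^3/2\}$ has probability at least $\beta^3/2$. By FKG we can couple $\sigma\le\tilde\sigma$, where $\tilde\sigma$ has the law conditioned on this event. By monotonicity,
$$G(\sigma)\le\mathsf d\big(Y(\sigma),Y(\tilde\sigma)\big)+G(\tilde\sigma).$$

Let $\sigma'$ be an independent copy of $\sigma$. Changing one bit at a time gives
$$\mathbb E\,\mathsf d\big(Y(\sigma),Y(\sigma')\big)^2\le|\mathcal J|\sum_{e\in\mathcal J}\mathbb E\,\mathsf d_e^2.$$
The same bound holds for the pair $\tilde\sigma,\sigma'$, with an extra factor $2\beta^{-3}$. Altogether, $\mathbb E\,G^2\le C\beta^{-9}|\mathcal J|\sum_{e\in\mathcal J}\mathbb E\,\mathsf d_e^2$. Summing over $x$ proves (4.6).

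By (4.5), (4.6) and the size of $b$, we have $r^{-b}\mathsf w(r)\le C(\mathcal S+\mathcal I)/r$ for $r_1\le r\le R/100$. Fixing $r_1$ large, we conclude that
$$\mathcal S\le\mathcal I+1. \tag{4.7}$$

*Step 4: crowded bits.* Apply Lemma 2.1 to the union of the crowded cubes. For $r=10^jr_*$, a crowded path joins $B(x,2R_0)$ to $\partial B(x,r)$ with probability at most $Cr^{d-m}$, uniformly over large $K$. Let $r_2\ge r_1$ be one of these scales. Let $Z_x$ be the first such scale $r\ge r_2$ with no crowded path of this kind.

For a crowded bit $e$ at $x$, put $z_e=\log(Y_e^1/Y_e^0)$. We claim that $z_e\le CZ_x^d$. If $Z_x>R$, this follows from $z_e\le\log L$. Otherwise, turn on one covering bit in each uncrowded cube meeting $B(x,Z_x)$. By (4.2), $f$ then does not depend on $e$, and FKG gives the claim.

By (4.4),
$$\mathcal D:=\sum_x\mathbb E\big[\mathbf 1_{\{x\text{ crowded}\}}Z_x^d\,W(x,r_1)^2\big]\le C\,\mathcal S\,r_2^{b+d}\big(\mathbb P[0\text{ crowded}]+r_2^{d-m}\big).$$
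Choose $r_2$, and then $K$, so that $M\mathcal D\le\mathcal S/2$.

Since $\mathsf d_e\le W(x,r_1)$, the crowded bits contribute at most $\mathcal S/2$ to $\mathcal I$. The other bits are unrevealed, and weighting by $f$ raises the mean of such a bit by at least $c\,\mathsf d_e$. By (2.3) they contribute at most $CT$. Now (4.7) gives $\mathcal S\le C(T+1)$.

Finally, revealing $e$ increases the mean of $-\log Y$ by
$$\log(1-p+p\exp z_e)-pz_e\le(1+z_e)\,\mathsf d_e^2.$$
Therefore $T'\le C\mathcal D\le C(T+1)$. ∎

### 4.4 Proof of Proposition 4.1

Let $R=\sqrt k$ and $L=2n^2$. Write $I_i=I_S(A_i)$ and $E=\bigcap_iI_i$. Then $E$ is an $R$-separation event depending only on $B_L$. We first show that the product measure $P=\mathbb P^R[\,\cdot\mid\mathcal G]$ satisfies
$$P[E]\le\prod_iP[I_i]^c. \tag{4.8}$$
Only finitely many bits matter, and we may assume $P[E]>0$.

For each $i$, explore the clusters meeting $\Lambda_i=\bigcup_{x\in A_i}B(x,k)$ as follows. At each step, consider the points known to be connected to $\Lambda_i$. Read the first unread bit whose balls meet $\Lambda_i$ or the closure of that set. When no such bit remains, the clusters meeting $\Lambda_i$ are known, and so $I_i$ is decided.

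On $E$, different explorations find different clusters. By (2.2), the balls of an uncrowded bit border at most $CK^d$ clusters. Hence, on $E$, each bit is read by at most $D$ explorations, for a constant $D$.

Let $Q=P[\,\cdot\mid E]$. Since $E$ is increasing, for any history $\mathcal F$ in which $e$ is unread,
$$Q[\sigma_e=1\mid\mathcal F]-p=(1-p)\,Q[e\text{ is pivotal for }E\mid\mathcal F].$$
Let $u_{i,t}$ be this quantity at step $t$ of exploration $i$, given the history of that exploration alone. Under $Q$ the exploration certifies $I_i$. The chain rule for relative entropy therefore gives
$$\log\frac1{P[I_i]}\le\frac1{p(1-p)}\,E_Q\sum_tu_{i,t}^2.$$

Now run the explorations one after another, in a uniformly random order. Call a step *fresh* if no earlier exploration has read its bit. Let $\tilde u_{i,t}$ be the quantity above given the entire past if the step is fresh, and $0$ otherwise.

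Given the configuration, each step is fresh with probability at least $1/D$. The mean of $\tilde u_{i,t}$ given the history of exploration $i$ is thus at least $u_{i,t}/D$. By the chain rule and the inequalities of Pinsker and Jensen,
$$\log\frac1{P[E]}\ge2E_Q\sum_{i,t}\tilde u_{i,t}^2\ge\frac2{D^2}\,E_Q\sum_{i,t}u_{i,t}^2.$$
This proves (4.8).

By Markov's inequality, with probability at least $4/5$, half of the indices satisfy $P[I_i]\le\sqrt v$. By Lemma 4.3, with probability at least $1/2$ we have $P[E]+1/L\ge c\,\mathbb P^R[E]^C$. The two events intersect, so
$$c\,\mathbb P^R[E]^C\le v^{cN}+1/L.$$
By (2.1), $\mathbb P[E]\le\mathbb P^R[E]+1/k$, and the proposition follows. ∎

## 5 Superposition of interfaces

Fix $\delta\in(0,1]$ and write $\ell=\log\log k$.

**Proposition 5.1.** *Assume (4.1). If $\varepsilon(k,n)\le3\ell^{-\delta}$, then $\varepsilon(k^\kappa,n)\le\ell^{-2}$.*

Throughout this section we assume $\varepsilon:=\varepsilon(k,n)\le3\ell^{-\delta}$. Quantities of the form $e^{O(\ell^3)}k^{-c}$ are smaller than $e^{-\ell^4}$, and we call them *negligible*.

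### 5.1 Pockets

A cluster is *long* if its diameter exceeds $2k^a$. A point $x$ is *ambiguous* if $B(x,k)$ meets two long clusters. This has probability at most $1/k$, by Corollary 3.2.

For a long cluster of diameter at most $n$, its *pocket* is the set of $x$ for which it is the only long cluster meeting $B(x,k)$. Pockets are disjoint, consist of bad points, and have diameter at most $2n$. In a spaced set without ambiguous points, a bad point is linked to another point if and only if the two share a pocket.

Let $\psi_t$ be the probability density proportional to $e^{-|u|/t}$. We measure the boundary of a set $\Pi$ by
$$\Delta_t^\Pi(r)=\mathrm{Prob}\big[\mathbf 1_\Pi(u)\ne\mathbf 1_\Pi(u+r\theta)\big],$$
where $u$ has density $\psi_t$ and $\theta$ is an independent uniform unit vector.

For an integer $h\ge2$, any vector of length $r'\le hr$ is a sum of $h$ vectors of length $r$. Rotating this chain uniformly gives
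$$\Delta^\Pi_t(r')\le h\,e^{hr/t}\,\Delta^\Pi_t(r). \tag{5.1}$$

Let $\mathcal P$ consist of all the pockets, together with the set of all bad points. The function $y\mapsto\mathbb E\sum_{\Pi\in\mathcal P}\mathbf 1_\Pi(0)\mathbf 1_\Pi(y)$ is continuous and positive definite. It is therefore the Fourier transform of a measure $\nu$ of mass at most $2\varepsilon$. For $0<s\le t$ set
$$v(s,t)=\int\min\Big(t|\zeta|,\,1,\,\frac1{s|\zeta|}\Big)\,\nu(d\zeta).$$

Let $\phi_z(\Pi)$ be the fraction of $B(z,s)$ lying in $\Pi$. The Fourier transform of the uniform law on $B_s$ is bounded by $C\min(1,1/(s|\zeta|))$. Hence
$$\mathbb E\sum_{\Pi\in\mathcal P}\big(\phi_z(\Pi)-\phi_{z'}(\Pi)\big)^2\le Cv(s,t)\qquad\text{if }|z-z'|\le2t. \tag{5.2}$$
Comparing integrands, we also have, for any sequence $t_i=2^it_0$,
$$\sum_iv(t_i/\ell,t_i)\le C\log\ell,\qquad\sum_iv(t_i,t_i)\le C,\qquad v(t_i,t_{i'})\le2\sum_{h=i}^{i'}v(t_h,t_h). \tag{5.3}$$

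### 5.2 Separating two samples

**Lemma 5.2.** *Let $k^{2a}\le s\le t\le n^2/2$ and $z,z'\in B_t$. Let $V\ge\max(v(s,t),e^{-2\ell})$ be smaller than a suitable constant, and put $j=\lceil4\log(1/V)\rceil$. Let $U$ and $U'$ consist of $j$ independent uniform points of $B(z,s)$ and $B(z',s)$, respectively.*

*Let $\mathcal U$ be the event that there are sets $A\subset U$ and $A'\subset U'$, each of size at least $0.9j$, such that the points of $A$ are bad and are not linked to those of $A'$. Then $\mathcal U$ has probability at most $V^{1/3}$.*

*Proof.* Partition the bad sample points into *classes*. Points in a common pocket form one class, and each remaining bad point is a class by itself. On $\mathcal U$, some union of classes contains at least $0.9j$ points of $U$ and at most $0.1j$ points of $U'$. We bound the probability of this larger event.

Replace the points of $U'$, one at a time, by uniform points of $B(z,s)$. For the replaced point, all that matters is whether it is bad, and which of the pockets already present contains it. By (5.2), the total change in probability is at most $Cj^2\sqrt V$.

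The $2j$ points are now exchangeable. Condition on the classes, and treat $U$ as a uniformly random half of the sample. By Hoeffding's inequality for sampling without replacement, a given union of classes is split as above with probability at most $e^{-0.32j}$. If there are at most $j/4$ classes, a union bound gives $2^{j/4}e^{-0.32j}\le e^{-j/8}$.

Up to a negligible error, the sample is spaced and has no ambiguous point. If there are more than $j/4$ classes, then some $\lceil j/4\rceil$ points are bad and pairwise unlinked. By Proposition 4.1 applied to singletons, this has probability at most $C4^j\varepsilon^{cj/4}$, plus a negligible term.

Since $\varepsilon$ is small and $e^{-j/8}\le\sqrt V$, the sum of all these bounds is at most $V^{1/3}$. ∎

### 5.3 The superposition lemma

We set $v(0,t)=\varepsilon$.

**Lemma 5.3.** *There are constants $c_1,\eta,N_0>0$ such that the following holds. Let $\beta\in(0,1]$ and $4k^a\le r\le t\le n^2/2$, and let $s=0$ or $k^{2a}\le s\le t$. Suppose that the integer $N$ and the number $V$ satisfy*
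$$N_0\le N\le\min(\ell,t/r)^2,\qquad c_1\beta N\ge\log N,\qquad\max\big(v(s,t),e^{-2\ell}\big)\le V\le N^{-20}.$$
*Then*
$$\mathbb P\big[\text{some pocket }\Pi\text{ has }\Delta_t^\Pi(r)\ge\beta\text{ and }\Delta^\Pi_t(s)\le\eta\beta\big]\le8^NV^{c_1\beta N/\log N}+e^{-2\ell}.$$

*Proof.* Let $\mathcal W$ be this event and $w$ its probability. We may assume $w\ge e^{-2\ell}$.

Choose $z_1,\dots,z_N\in B_t$ at mutual distance at least $r$. If $s>0$, let $U_i$ consist of $j$ uniform points of $B(z_i,s)$, with $j$ as in Lemma 5.2. If $s=0$, let $j=1$ and $U_i=\{z_i\}$. Put $S=\bigcup_iU_i$.

*Random copies.* Sample the process conditioned on $\mathcal W$, and choose a witnessing pocket. Translate everything by $-u$, where $u$ has density $\psi_t$, and then apply a uniform rotation. The resulting configuration has law at most $\mathbb P/w$. Call the displaced pocket $\Pi'$.

For $x\in B_t$ and any $y$, the probability that $\Pi'$ contains exactly one of $x,y$ is within a factor $e$ of the mean of $\Delta_t^\Pi(|x-y|)$. Let $\chi_i=\mathbf 1_{\Pi'}(z_i)$. Call $x\in U_i$ an *error* if $\mathbf 1_{\Pi'}(x)\ne\chi_i$. By (5.1) with $h=2$:

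- for $i\ne i'$, we have $\chi_i\ne\chi_{i'}$ with probability at least $\beta'=c\beta$;
- each sample point is an error with probability at most $C\eta\beta$.

The *type* of the copy is the vector $(\chi_i)$ together with the number of errors. There are at most $\Theta=2^N(Nj+1)$ types.

Take $J=\lceil40\log N/\beta'\rceil$ independent copies, and let $\boldsymbol\chi_i\in\{0,1\}^J$ list the values of $\chi_i$. Each of the following holds with probability at least $9/10$.

1. Given $S$, each of the $J$ observed types has probability at least $1/(10J\Theta)$.
2. The words $\boldsymbol\chi_i$ are at mutual Hamming distance at least $\beta'J/2$, by Chernoff's bound.
3. The total number of errors is at most $C\eta\beta JNj$, by Markov's inequality.
4. The set $S$ is spaced. If $s>0$, then moreover for every pair $U_i,U_{i'}$ the event of Lemma 5.2 has probability at most $V^{1/6}$ given $S$.For the last item we used Markov's inequality and $N^2V^{1/6}\le N^{-4/3}$. Fix a sample $S$ and $J$ types with all four properties.

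*Superposing the copies.* For a type $\tau$, let $\mathcal R_\tau$ be the event that $I_S(A)$ occurs for some $A\subset S$ which differs from $\bigcup_{i:\chi_i=1}U_i$ in the prescribed number of points. This event is increasing.

A copy of type $\tau$ with no ambiguous sample point satisfies $\mathcal R_\tau$, with $A=S\cap\Pi'$. Hence each of our $J$ types satisfies
$$\mathbb P[\mathcal R_\tau]\ge\frac w{10J\Theta}-\frac{Nj}k\ge\frac w{20J\Theta}.$$
By FKG, the intersection $\mathcal R$ of these $J$ events has probability at least $(w/(20J\Theta))^J$.

*Decoding.* On $\mathcal R$, choose the $J$ witnessing sets. Give each sample point the word in $\{0,1\}^J$ that records which of these sets contain it. Points with different words are not linked, and points with a nonzero word are bad.

Let $A_i$ be the set of points of $U_i$ whose word is at distance less than $\beta'J/4$ from $\boldsymbol\chi_i$. By property 2, these Hamming balls are disjoint. So there is no link between different sets $A_i$, and all but at most one of these sets consist of bad points. By property 3, at most $C\eta Nj$ sample points lie in no $A_i$.

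There is thus a family of at least $N/2$ indices whose sets $A_i$ are bad and satisfy $|A_i|\ge(1-C\eta)j\ge0.9j$. When $\eta$ is small, the number of possible such families of sets is at most $2^NV^{-\eta'N}$, where $\eta'\to0$ as $\eta\to0$.

Fix one such family, and let $S'$ be the union of its sets. Each event $I_{S'}(A_i)$ has probability at most $V^{1/6}$. This follows from property 4 if $s>0$, and from $\varepsilon\le V$ if $s=0$. By Proposition 4.1, for small $\eta$ and large $N_0$,
$$\mathbb P[\mathcal R]\le2^NV^{-\eta'N}\big(CV^{cN}+k^{-c}\big)\le V^{c'N}.$$

Comparing the two bounds on $\mathbb P[\mathcal R]$ gives $w\le20J\Theta\,V^{c'N/J}$. For small $c_1$ we have $J\le N$ and $c'N/J\ge c_1\beta N/\log N+1$. Since $20J\Theta\le8^N/V$, the lemma follows. ∎

**Corollary 5.4.** *For all constants $\beta,Q>0$, all large $k$, and $k^{2a}\le s\le n^2/2$, the probability that some pocket has $\Delta_s^\Pi(s)\ge\beta$ is at most $\ell^{-Q}$.*

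*Proof.* By (5.1), such a pocket has $\Delta^\Pi_s(s/h)\ge\beta/(eh)$. Apply Lemma 5.3 at scale $s$, with single-point samples, $r=s/h$, $N=h^2$ and $V=3\ell^{-\delta}$. The exponent of $V$ is of order $\beta h/\log h$, so a large constant $h$ suffices. ∎

### 5.4 Proof of Proposition 5.1

Let $t_0=k^{3a}$. If every cluster meeting $B_{k^\kappa}$ has diameter at most $n$, then all points of $B_{t_0}$ are bad. We bound the probability of the latter event.

Take $N$ uniform points in $B_{t_0}$, with $N$ a large constant. Suppose that all of $B_{t_0}$ is bad, and that no pocket fills a fraction $\alpha=N^{-2}$ of it. Then, with probability at least $1/2$, no two of the points share a pocket. By Proposition 4.1, this situation has probability at most $C\varepsilon^{cN}$ plus a negligible term, which is less than $\ell^{-3}$.

Otherwise, let $\Pi$ be a pocket that fills a fraction at least $\alpha$ of $B_{t_0}$. Let $t=2^it_0$ be the last such scale at which it fills a fraction at least $\alpha$ of $B_t$. Then $t\le Cn$, so there are at most $Ce^\ell$ possible values of $t$. Independent uniform points of $B_t$ and $B_{2t}$ are separated by $\Pi$ with probability at least $\alpha/2$. By (5.1),
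$$\Delta_t^\Pi(t)\ge\beta_0:=c\alpha.$$

We now fix the constants. Choose $h$ so that $\beta_1=\beta_0/(eh)$ satisfies $c_1\beta_1h^2/\log(h^2)\ge4/\delta$, and $h^2\ge N_0$. By (5.1), $\Delta_t^\Pi(t/h)\ge\beta_1$. Put $\beta_2=\eta\beta_1$ and $\beta_3=\eta\beta_2$, and fix $Q\ge\max\big(40,10/(c_1\beta_2)\big)$.

Select a *grid* among the possible scales. Start from $t_0$, and after a grid scale $s$ take the first scale $t>s$ with $v(s,t)>\ell^{-Q}$. By (5.3), the grid has at most $C\ell^Q$ elements. Let $s(t)$ be the largest grid scale not exceeding $t$. One of three cases occurs.

*Case 1: $\Delta_t^\Pi(t/\ell)\le\beta_2$.* Apply Lemma 5.3 with
$$r=t/h,\qquad s=t/\ell,\qquad\beta=\beta_1,\qquad N=h^2,\qquad V=\max\big(v(t/\ell,t),e^{-2\ell}\big).$$
Since $V\le6\ell^{-\delta}$ and the exponent of $V$ is at least $4/\delta$, the probability for a given $t$ is at most $C\ell^{-3}v(t/\ell,t)+Ce^{-2\ell}$. By (5.3), the sum over $t$ is at most $C\ell^{-3}\log\ell$.

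*Case 2: $\Delta_t^\Pi(t/\ell)>\beta_2$ and $\Delta_t^\Pi(s(t))\le\beta_3$.* Here $s(t)<t$, because $\Delta^\Pi_t(t)\ge\beta_0>\beta_3$. Hence $v(s(t),t)\le\ell^{-Q}$. Apply Lemma 5.3 with
$$r=t/\ell,\qquad s=s(t),\qquad\beta=\beta_2,\qquad N=\lfloor\ell^2\rfloor,\qquad V=\ell^{-Q}.$$
The resulting bound is at most $8^Ne^{-5N}+e^{-2\ell}$. The sum over $t$ is at most $Ce^{-\ell}$.

*Case 3: $\Delta_t^\Pi(s)>\beta_3$, where $s=s(t)$.* Since $\psi_t\le C\,\psi_t*\psi_s$, we have
$$\int\psi_t(u)\,\Delta_s^{\Pi-u}(s)\,du\ge2\beta_4$$
for a constant $\beta_4>0$. Let $Z_s$ be the stationary random set of those $u$ for which some pocket $\Pi$ has $\Delta_s^{\Pi-u}(s)\ge\beta_4$. Then $\int_{Z_s}\psi_t\ge\beta_4$.

The density $\psi_t$ is a mixture of uniform laws on centered balls. So $Z_s$ fills a fraction at least $\beta_4$ of some centered ball. By Wiener's maximal ergodic inequality [19], this has probability at most $C\,\mathbb P[0\in Z_s]/\beta_4$, which is at most $C\ell^{-Q-3}$ by Corollary 5.4. This bound covers all $t$ with $s(t)=s$ at once. The sum over the grid is at most $C\ell^{-3}$.

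The total probability is $O(\ell^{-3}\log\ell)$, which is at most $\ell^{-2}$ for large $k$. ∎

## 6 Proof of main results

### 6.1 Proof of Theorem 1.1

Part 1 was proved in Section 2.2. For part 2 we may assume $\delta\le1$. We show that, at $\lambda^\star$,
$$\varepsilon\big(k,k^{\kappa^2}\big)\ge(\log\log k)^{-\delta}\qquad\text{for all large }k. \tag{6.1}$$
This gives part 2 with $\gamma=\kappa^2+1$.

Suppose that (6.1) fails for some large $k_0$. Put $k_{i+1}=k_i^\kappa$ and $\ell_i=\log\log k_i$. By continuity, there is $\lambda\in(\lambda^\star,2\lambda^\star)$ at which the following statement holds for $i=0$:
$$\varepsilon(k_i,k_{i+2})\le\ell_i^{-\delta},\qquad\text{and}\qquad\mathsf H(k_{i+2}/3)\text{ holds}. \tag{6.2}$$
We prove (6.2) at this $\lambda$ for all $i$, by induction.

Assume (6.2) for $i$. Let $F_i$ be the event that $B_{k_{i+1}}$ meets two clusters of diameter greater than $k_{i+2}$. Corollary 3.2 gives $\mathbb P[F_i]\le1/k_{i+1}$. For $k_{i+2}\le n\le k_{i+3}$ we have
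$$\varepsilon(k_i,n)\le\varepsilon(k_i,k_{i+2})+\varepsilon(k_{i+1},n)+\mathbb P[F_i].$$

By Proposition 5.1, the bound $\varepsilon(k_i,n)\le3\ell_i^{-\delta}$ therefore implies $\varepsilon(k_i,n)\le2\ell_i^{-\delta}$. The first bound holds at $n=k_{i+2}$. By Lemma 2.3, the function $\varepsilon(k_i,\cdot)$ cannot jump across the gap between the two bounds. So the first bound holds up to $n=k_{i+3}$, and Proposition 5.1 gives
$$\varepsilon(k_{i+1},k_{i+3})\le\ell_i^{-2}\le\ell_{i+1}^{-\delta}. \tag{6.3}$$

A union bound and FKG then give
$$\mathbb P[0\leftrightarrow\partial B_{k_{i+3}/3}]\ge ck_{i+1}^{-d}\ge c_0(k_{i+2}/3)^{-d}.$$
This extends $\mathsf H$ up to $k_{i+3}/3$ and completes the induction.

Since $\ell_i$ grows linearly in $i$, both $\ell_i^{-2}$ and $\mathbb P[F_i]$ are summable. By (6.3) and Borel–Cantelli, almost surely, for all large $i$, the ball $B_{k_i}$ meets a cluster of diameter greater than $k_{i+2}$ and $F_i$ fails. These clusters must all coincide, so there is an unbounded cluster at $\lambda>\lambda^\star$. This contradicts the definition of $\lambda^\star$, and proves (6.1). ∎

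### 6.2 Proof of Theorem 1.2

Let $r_0$ be large and $r_{i+1}=r_i^{2\gamma}$. Consider the event that the balls of radius at most $r_i/4$ separate $B_{r_i}$ from $\partial B_{r_i^\gamma}$. These events depend on disjoint sets of balls, so they are independent. By Theorem 1.1 and (2.1), the $i$-th one has probability at least $c(i+1)^{-\delta}$ at $\lambda^\star$.

At least $c\log\log r$ of these annuli lie in $B_r$. Hence
$$\mathbb P_{\lambda^\star}[0\leftrightarrow\partial B_r]\le\exp\big(-c(\log\log r)^{1-\delta}\big).$$
Since $\delta$ is arbitrary, the constant $c$ can be removed. Finally, an unbounded cluster is open and would contain a rational point, so almost surely none exists. ∎

## 7 Open problems

The main remaining question is whether Theorem 1.2 holds under a finite $d$-th moment alone, as it does in the plane. Our larger exponent is needed above all in Section 4. There a ball of radius $r$ is imitated by smaller balls at a cost polynomial in $r$, and the tail of $\mu$ must pay that cost. We have not optimized $m(d)$, and reaching $m=d$ seems to require a different treatment of balls that border many clusters.

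The rate in Theorem 1.2 is also far from the expected power law. A first step would be to replace $(\log\log r)^{-\delta}$ in Theorem 1.1 by a constant.
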